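\documentclass[reqno,12pt]{article}
\usepackage{a4wide,amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\bb}{\boldsymbol{b}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\g}{\mathfrak g}
\newcommand{\sfd}{{\sf d}}
\newcommand{\sfq}{{\sf q}}
\newcommand{\sfX}{{\sf X}}
\newcommand{\sfY}{{\sf Y}}
\renewcommand{\d}{{\mathrm d}}
\renewcommand{\div}{\mathop{\rm div}\nolimits}
\newcommand{\dist}{\mathop{\rm dist}\nolimits}
\newcommand{\ep}{\varepsilon}

\newenvironment{proof}{\par\medskip\noindent{\em Proof.}\rm}{\hfill$\square$\par\medbreak}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
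\newtheorem{remark}[theorem]{Remark}

\title{Boundaries of sets of finite perimeter \\ without derivations and without parametrizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the parametric form of De Giorgi's structure theorem holds in a Carnot group only if the group is abelian. In every other Carnot group there is a domain with intrinsic $C^1$ boundary whose perimeter measure vanishes on all Lipschitz images of subsets of vertical hyperplanes. In the Heisenberg groups this proves that the rectifiability of Pauls and that of Franchi, Serapioni and Serra Cassano are not equivalent. Moreover no metric space of $\sigma$-finite measure can replace the hyperplanes as a bi-Lipschitz model, and in the first Heisenberg group a perimeter measure may carry no nonzero Weaver derivation.
\end{abstract}

\section*{Introduction}

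A first order calculus is available on every complete and separable metric measure space. In the approach of Di Marino \cite{DM} one tests functions against Weaver's derivations \cite{W00}, and calls Sobolev or $BV$ those that can be integrated by parts; relaxation and test plans lead to the same spaces \cite{AGS,ADM,AILP}. For a characteristic function $\chi_E$ this produces the perimeter measure $|D\chi_E|$, which carries the boundary term. In $\R^n$ the formula reads
$$ \int_E \div {\bf v}\,\d x=-\int {\bf v}\cdot\nu_E\,\d|D\chi_E| \qquad \forall\,{\bf v}\in C^\infty_c(\R^n;\R^n), $$
and De Giorgi's theorem \cite{DG} describes the space on which the last integral is computed:
\begin{equation}\label{eq:dg}
|D\chi_E|\Big(\R^n\setminus\bigcup_{i=1}^\infty f_i(A_i)\Big)=0,\qquad A_i\subseteq\R^{n-1},\quad f_i\ \text{bi-Lipschitz}.
\end{equation}
Thus all boundaries are assembled from pieces of a single model, and each of them is again a metric measure space with $n-1$ independent derivations. A basic problem in the metric theory of $BV$ functions is to understand how much of this survives. In Ahlfors regular spaces with a Poincar\'e inequality the perimeter is comparable to a Hausdorff measure of codimension one \cite{Amb}, and \eqref{eq:dg} has been extended to ${\sf RCD}(K,N)$ spaces \cite{BPS}, whose generic tangents are Euclidean. Beyond these, the natural test is given by Carnot groups: with their sub-Finsler distances they are exactly the locally compact geodesic spaces that are homogeneous and self-similar \cite{LD}.

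In Carnot groups there are two notions of rectifiable hypersurface. Franchi, Serapioni and Serra Cassano use level sets of intrinsic $C^1$ functions, and prove in step two that perimeter measures are concentrated on countably many of them \cite{FSSC01,FSSC03}; see \cite{AKLD,DLMV} for higher step. Pauls \cite{Pauls} follows \eqref{eq:dg} and uses Lipschitz images of subsets of a model group, which for hypersurfaces is a vertical hyperplane. Whether the two notions agree in the Heisenberg groups $\He^n$ has been an open problem, see \cite{DFO}. Countable Lipschitz parametrizations exist for Euclidean $C^1$ surfaces in $\He^1$ \cite{CP,BV}, for $C^\infty$ hypersurfaces in $\He^n$ \cite{ALD}, and for intrinsic $C^{1,\alpha}$ hypersurfaces in $\He^n$ \cite{DFO}. In the negative direction, Bigolin and Vittone \cite{BV} found an intrinsic $C^1$ surface in $\He^1$ that has no bi-Lipschitz parametrization by an \emph{open} subset of a vertical plane near one of its points. Antonelli and Le Donne \cite{ALD} found one particular Carnot group containing a smooth hypersurface that is purely unrectifiable in the sense of Pauls, because its tangent groups fall into uncountably many isomorphism classes. This cannot happen in $\He^n$, where all vertical hyperplanes are isometric. (Intrinsic regular surfaces can also be very irregular for the Euclidean distance \cite{KSC}; see also \cite{MM}. Here only the intrinsic distance is used.)

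In this paper we decide the validity of \eqref{eq:dg} in all Carnot groups. Let $\G$ be a non-abelian one, of Hausdorff dimension $Q$. We prove the following.
\begin{itemize}
\item[(a)] There is a domain in $\G$ with intrinsic $C^1$ boundary whose perimeter measure vanishes on every Lipschitz image of a subset of a vertical hyperplane (Theorem \ref{thm:planes}). In particular the two notions of rectifiability differ in every $\He^n$. For $n\ge2$ the boundary is even a Euclidean $C^1$ hypersurface without characteristic points.
\item[(b)] Changing the model does not help. For every complete and separable metric space $\sfY$ with $\sigma$-finite $\Ha^{Q-1}$ measure there is such a domain whose perimeter measure vanishes on every bi-Lipschitz image of a subset of $\sfY$ (Theorem \ref{thm:models}).
\item[(c)] In $\He^1$ the boundary in (a) carries no nonzero Weaver derivation, and its perimeter measure is concentrated on a purely $1$-unrectifiable set (Theorem \ref{thm:noder}). So the calculus of \cite{DM} is trivial on it.
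\end{itemize}
By \cite{DFO}, in $\He^n$ the normal in (a) cannot be H\"older continuous. We do not determine the critical modulus of continuity.

The difficulty is that a parametrization is only defined on a measurable set, and may use the holes of this set to evade a differential constraint, as in Alberti's theorem \cite{Alb}. We build surfaces for which evading the constraint has a cost at each of infinitely many scales. The costs have a divergent sum, while the oscillations of the normal still converge.

In Section \ref{sec:one} we do this in $\He^1$, by corrugating a surface along its horizontal curves, in the spirit of the examples of Naor and Young \cite{NY}. Derivations are then excluded by uniformly small Lipschitz functions with large derivative, a device that goes back to \cite{ACP}. In Section \ref{sec:n} we treat $\He^n$, $n\geq 2$. Here an orthogonality argument of Dorronsoro type \cite{Dor} gives a scale at which a parametrization is almost affine, and integration by parts shows that it cannot follow the corrugation. In Section \ref{sec:all} we pass to arbitrary groups and arbitrary models.

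\section{Boundaries as metric measure spaces}

Metric measure spaces $(\sfX,\sfd,\mm)$ are complete and separable, with $\mm$ finite on bounded sets. We write ${\rm Lip}_0$ for the Lipschitz functions with bounded support and ${\rm lip}_a f(x)=\lim_{r\to0}{\rm Lip}(f,B_r(x))$. In both constructions the scales are grouped in blocks
$$ I_j=\{2^j,\dots,2^{j+1}-1\},\qquad\text{and we put }N_k=2^j\text{ for }k\in I_j. $$

\subsection{Derivations}

As in \cite{DM}, a derivation is a linear map $\bb:{\rm Lip}_0\to L^0(\mm)$ that obeys the Leibniz rule and satisfies $|\bb(f)|\le|\bb|\,{\rm lip}_af$ for some $|\bb|\in L^0(\mm)$. By locality it acts on locally Lipschitz functions.

\begin{definition}
A derivation $\bb$ with $|\bb|\in L^1_{\rm loc}(\mm)$ is a Weaver derivation if $\int\varphi\,\bb(f_j)\,\d\mm\to0$ for every $\varphi\in{\rm Lip}_0$ and every sequence $(f_j)$ which, on each bounded set, is equi-Lipschitz and converges uniformly to $0$.
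\end{definition}

This is the case whenever $|\bb|$ and $\div\bb$ are in $L^1_{\rm loc}$, since then $\int\varphi\,\bb(f_j)\,\d\mm=-\int f_j(\varphi\div\bb+\bb(\varphi))\,\d\mm$. These are the only derivations used in \cite{DM} to define $W^{1,p}$ and $BV$.

\subsection{Regular domains in Carnot groups}

Let $\G$ be a Carnot group with Lie algebra $\g_1\oplus\dots\oplus\g_s$, dilations $\delta_r$ and homogeneous dimension $Q$. A scalar product on $\g_1$ determines the Carnot--Carath\'eodory distance $\sfd$ and the horizontal gradient $\nabla$; our results do not depend on its choice. The balls centred at the identity are denoted by $B_r$, and $\pi:\G\to\g_1$ is the canonical homomorphism. The distance is geodesic, and a Lipschitz curve $\gamma$ has metric speed $|(\pi\circ\gamma)'|$ almost everywhere. On $\G$ with its Haar measure, the total variation defined by derivations is the usual horizontal one \cite{DM,ADM,Mir}.

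A continuous function is of class $C^1_H$ if its distributional horizontal gradient is continuous. Such a function obeys the chain rule along Lipschitz curves, and so, locally uniformly,
\begin{equation}\label{eq:taylor}
\Phi(p')-\Phi(p)=\langle\nabla\Phi(p),\pi(p^{-1}p')\rangle+o(\sfd(p,p')).
\end{equation}

\begin{definition}
An open set $E\subseteq\G$ is a regular domain if, near every point of $\partial E$, it has the form $\{\Phi>0\}$ with $\Phi\in C^1_H$ and $\nabla\Phi\ne0$.
\end{definition}

We will use two known facts.
\begin{itemize}
\item[(F1)] A regular domain $E$ has locally finite perimeter, and $|D\chi_E|$ has the same null sets as the restriction of $\Ha^{Q-1}$ to $\partial E$ \cite{FSSCi,Amb}.
\item[(F2)] If $\Phi\in C^1_H(\G)$ has bounded gradient and $v\Phi\ge c>0$ for some $v\in\g_1$, then $\{\Phi=0\}$ is an entire intrinsic Lipschitz graph, hence it is Ahlfors $(Q-1)$-regular \cite{FS}.
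\end{itemize}

The Heisenberg group $\He^n$ is $\R^n\times\R^n\times\R$ with the product
$$(x,y,z)(x',y',z')=(x+x',\,y+y',\,z+z'+y\cdot x')$$
and the orthonormal horizontal frame $X_i=\partial_{x_i}+y_i\partial_z$, $Y_i=\partial_{y_i}$. It has $Q=2n+2$, and
\begin{equation}\label{eq:dist}
|z'-z-y\cdot(x'-x)|\le C\,\sfd\big((x,y,z),(x',y',z')\big)^2.
\end{equation}
We call rotations its isometric automorphisms. They form a compact group, which commutes with the dilations and is transitive on horizontal unit vectors.

\subsection{The differential of a parametrization}

A vertical hyperplane is a subgroup $\W=\{\langle\nu,\pi\rangle=0\}$, where $\nu\in\g_1$ is a unit vector. We endow it with the distance $\sfd$; then $\Ha^{Q-1}$ is a Haar measure on $\W$, and the first layer of $\W$ is $\nu^\perp$.

Let $A$ be a compact subset of a vertical hyperplane, or of a Carnot group, and let $f:A\to\G$ be Lipschitz. For almost every $p\in A$ we denote by $Df(p)$ the linear map $v\mapsto v(\pi\circ f)(p)$ from the first layer of the domain to $\g_1$. It is computed with any Lipschitz extension of $\pi\circ f$. On each line $t\mapsto p\exp(tv)$ the map $f$ extends to a Lipschitz curve in $\G$. Hence, by the chain rule and Fubini's theorem,
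\begin{equation}\label{eq:tang}
\Phi\in C^1_H,\quad f(A)\subseteq\{\Phi=0\}\quad\Longrightarrow\quad {\rm Im}\,Df(p)\perp\nabla\Phi(f(p))\quad\text{for a.e. }p\in A.
\end{equation}

\begin{lemma}\label{lem:sard}
Let $\W$ be a vertical hyperplane, $A\subset\W$ compact and $f:A\to\G$ Lipschitz. If $A_0\subseteq A$ is the set where $Df$ is undefined or not injective, then $\Ha^{Q-1}(f(A_0))=0$.
\end{lemma}

\begin{proof}
Embed $\G$ isometrically in $\ell^\infty$ and extend $f$ to an $L$-Lipschitz map $\W\to\ell^\infty$, with $L\ge1$. Fix $\ep\in(0,1/4)$. Up to a null set, $A_0$ is a finite disjoint union of Borel sets $A_v$, where $v$ is a horizontal unit vector of $\W$ and $|Df(v)|\le\ep$ on $A_v$. By the formula for the metric speed and the density theorem on lines, for almost every $p\in A_v$ we have
$$\|f(p\exp(tv))-f(p)\|\le2\ep|t|\qquad\text{for all small }t.$$
So, up to a set of arbitrarily small measure, $A_v$ is a compact set $K$ on which this holds for all $|t|\le r_0$.

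Given $r<r_0$, choose $p_1,\dots,p_J\in K$ whose images form a maximal $7L\ep r$-separated subset of $f(K)$. The $\ep r$-neighbourhood in $\W$ of the segment $p_i\exp([0,r]v)$ is mapped into the ball of radius $3L\ep r$ centred at $f(p_i)$. Therefore these neighbourhoods are disjoint. Each has measure at least $c\,\ep^{-1}(\ep r)^{Q-1}$ and lies within distance $2r$ of $K$. This bounds $J(\ep r)^{Q-1}$, and letting $r\to0$ we get
$$\Ha^{Q-1}(f(K))\le CL^{Q-1}\ep\,\Ha^{Q-1}(K).$$
Since $f$ is Lipschitz, the same holds with $A_v$ in place of $K$. We sum over $v$ and let $\ep\to0$.
\end{proof}

\section{A boundary without derivations}\label{sec:one}

In this section we work in $\He^1$, with $X=\partial_x+y\partial_z$ and $Y=\partial_y$. Functions of $(x,z)$ are also regarded as functions on $\He^1$, and for a smooth $\phi(x,z)$ we set $\mathcal B\phi=\partial_x\phi+\phi\,\partial_z\phi$. We need a theorem of Ambrosio, Serra Cassano and Vittone \cite{ASV}.
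\begin{itemize}
\item[(F3)] Let $\phi_k$ be smooth, and suppose that $\phi_k\to\phi$ and that $\mathcal B\phi_k$ converges, both locally uniformly. Then $E=\{y>\phi(x,z)\}$ is a regular domain, with local defining functions such that $Y\Phi>0$. Moreover $|D\chi_E|$ has the same null sets as the image of $\d x\,\d z$ under the map $(x,z)\mapsto(x,\phi(x,z),z)$.
\end{itemize}

\subsection{Construction of the surface}

\begin{proposition}\label{prop:theta}
There are a regular domain $E_1=\{y>\phi(x,z)\}$ as in (F3), with boundary $\Gamma_1$, and smooth functions $\Theta_j(x,z)$ such that:
\begin{itemize}
\item[(i)] on every bounded subset of $\Gamma_1$ the functions $\Theta_j$ are equi-Lipschitz and converge uniformly to $0$, and the functions $X\Theta_j$ are equibounded;
\item[(ii)] $X\Theta_j\to1/2$ at $\Ha^3$-almost every point of $\Gamma_1$.
\end{itemize}
\end{proposition}

\begin{proof}
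Let $\ep_k=1/N_k$. Then $\sum_{k\in I_j}\ep_k=1$, $\sum_{k\ge1}\ep_k^2=2$ and $2^{-k}\le\ep_k$. Let $R_k=[-k,k]^2$ and fix $\eta_k\in C^\infty_c(\R^2;[0,1])$ equal to $1$ on $R_k$.

\textbf{Step 1: the corrugations.} Put $\phi_0=0$ and suppose that $\phi_{k-1}\in C_c^\infty(\R^2)$ has been defined. Let $u_k(x,z)$ be the value at time $0$ of the solution of $\zeta'(t)=\phi_{k-1}(t,\zeta(t))$ with $\zeta(x)=z$. Then $u_k$ is smooth and
$$\partial_zu_k>0,\qquad(\partial_x+\phi_{k-1}\partial_z)u_k=0.$$
For a large number $\lambda_k$ we define
$$\rho_k=(\lambda_k\partial_zu_k)^{-1/2},\qquad\psi_k=\ep_k\eta_k\rho_k\sin(\lambda_ku_k),\qquad\phi_k=\phi_{k-1}+\psi_k.$$
As $\lambda_k\to\infty$ we have $\rho_k\to0$ in $C^1_{\rm loc}$. Therefore, uniformly on $\R^2$,
$$\mathcal B\phi_k-\mathcal B\phi_{k-1}=(\partial_x+\phi_{k-1}\partial_z)\psi_k+\psi_k\partial_z\phi_{k-1}+\psi_k\partial_z\psi_k=\tfrac12\ep_k^2\eta_k^2\sin(2\lambda_ku_k)+o(1).$$
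Set $m_0=1$ and $m_k=\min_{R_k}\rho_k$. We take $\lambda_k$ so large that
\begin{gather}
|\mathcal B\phi_k-\mathcal B\phi_{k-1}|\le\ep_k^2\ \text{ on }\R^2,\qquad \rho_k\le4^{-k}m_{k-1}\ \text{ on }{\rm supp}\,\eta_k,\label{eq:c1}\\
|X\rho_k|\le2^{-k}\quad\text{and}\quad10\rho_k\|\partial_z\phi_{k-1}\|_\infty\le1\quad\text{on }[-k,k]^3,\label{eq:c2}\\
\Big|\int_{R_l}\cos(2\lambda_ku_k)\cos(2\lambda_iu_i)\,\d x\,\d z\Big|\le2^{-k}\qquad\text{for }i<k,\ l\le k.\label{eq:c3}
\end{gather}
The last condition can be met by the Riemann--Lebesgue lemma, since $\partial_zu_k>0$. By \eqref{eq:c1} both $\phi_k$ and $\mathcal B\phi_k$ converge uniformly, so (F3) applies to $\phi=\lim\phi_k$. Moreover
\begin{equation}\label{eq:tail}
|\mathcal B\phi_k|\le2,\qquad|\phi-\phi_k|\le4^{-k}m_k.
\end{equation}

\textbf{Step 2: the test functions.} We set
$$\vartheta_k=-\rho_k\cos(\lambda_ku_k),\qquad\Theta_j=\sum_{k\in I_j}\vartheta_k,\qquad w_k=y-\phi_{k-1}(x,z).$$
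By \eqref{eq:c1}, $\Theta_j\to0$ locally uniformly. Since $Xu_k=w_k\partial_zu_k$, we have
\begin{equation}\label{eq:Xth}
X\vartheta_k=\frac{w_k}{\rho_k}\sin(\lambda_ku_k)-(X\rho_k)\cos(\lambda_ku_k),\qquad Y\vartheta_k=0.
\end{equation}
On $\Gamma_1\cap[-k,k]^3$, \eqref{eq:tail} gives $|w_k/\rho_k-\ep_k\sin(\lambda_ku_k)|\le4^{-k}$, and so $|X\vartheta_k-\ep_k\sin^2(\lambda_ku_k)|\le2^{1-k}$. Hence, uniformly on bounded subsets of $\Gamma_1$,
$$X\Theta_j=\frac12-\frac12\sigma_j+o(1),\qquad\text{where }\sigma_j=2^{-j}\sum_{k\in I_j}\cos(2\lambda_ku_k).$$
In particular the $X\Theta_j$ are equibounded there. By \eqref{eq:c3} we have $\int_{R_l}\sigma_j^2\le(4l^2+1)2^{-j}$ as soon as $2^j\ge l$. This is summable in $j$, so $\sigma_j\to0$ almost everywhere in $\R^2$. Now (ii) follows from (F1) and (F3).

\textbf{Step 3: the Lipschitz bound.} Fix a bounded set $\Omega\subset\Gamma_1$, and take $k$ so large that all geodesics with endpoints in $\Omega$ lie in $[-k,k]^3$. Let $p,p'\in\Omega$, and put $l=\sfd(p,p')$ and $\rho=\rho_k(p)$. We claim that
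\begin{equation}\label{eq:lipk}
|\vartheta_k(p)-\vartheta_k(p')|\le5\ep_kl+8\min\{\rho,\,l^2/\rho\}.
\end{equation}
If $l\ge\rho$, this follows from $|\vartheta_k(p)|+|\vartheta_k(p')|\le\rho_k(p)+\rho_k(p')\le2\rho+2^{-k}l$.

Suppose that $l<\rho$, and follow a geodesic from $p$ to $p'$. Along it $\rho_k\ge\rho/2$. We have
$$Yw_k=1,\qquad Xw_k=-\mathcal B\phi_{k-1}-w_k\partial_z\phi_{k-1},$$
so \eqref{eq:c2} and \eqref{eq:tail} give $|\nabla w_k|\le4$ wherever $|w_k|\le10\rho$. Since $|w_k(p)|\le2\ep_k\rho$, it follows that $|w_k|\le2\ep_k\rho+4l\le6\rho$ on the whole geodesic. By \eqref{eq:Xth} we get $|\nabla\vartheta_k|\le5\ep_k+8l/\rho$ there, and this proves \eqref{eq:lipk}.

Finally $\rho_{k+1}(p)\le\rho_k(p)/2$, so the minima in \eqref{eq:lipk} add up to at most $4l$. Summing over $k\in I_j$, we find that $\Theta_j$ is $37$-Lipschitz on $\Omega$ for all large $j$.
\end{proof}

\subsection{Vanishing of derivations}

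We denote by $\Gamma_1'$ the Borel set of points of $\Gamma_1$ at which $X\Theta_j\to1/2$.

\begin{theorem}\label{thm:noder}
Let $\mm=|D\chi_{E_1}|$. Then:
\begin{itemize}
\item[(i)] every Weaver derivation on $(\Gamma_1,\sfd,\mm)$ is zero; in particular $W^{1,p}(\Gamma_1,\sfd,\mm)=L^p(\mm)$ for $1\le p<\infty$, with vanishing weak gradients;
\item[(ii)] $\mm$ is concentrated on $\Gamma_1'$, and every Lipschitz curve $\gamma:[0,1]\to\He^1$ has zero speed almost everywhere on $\gamma^{-1}(\Gamma_1')$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $\bb$ be a Weaver derivation, and let $\Phi$ be of class $C^1_H$ on an open subset of $\He^1$. For rational $\alpha,\beta$ we have ${\rm lip}_a(\Phi-\alpha x-\beta y)\le|\nabla\Phi-(\alpha,\beta)|$. Applying the locality bound to these countably many functions, we get
\begin{equation}\label{eq:chain}
\bb(\Phi)=X\Phi\;\bb(x)+Y\Phi\;\bb(y)\qquad\mm\text{-a.e. on that open set.}
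\end{equation}
By Proposition \ref{prop:theta} and dominated convergence, for every $\varphi\in{\rm Lip}_0$,
$$0=\lim_{j\to\infty}\int\varphi\,\bb(\Theta_j)\,\d\mm=\lim_{j\to\infty}\int\varphi\,X\Theta_j\,\bb(x)\,\d\mm=\frac12\int\varphi\,\bb(x)\,\d\mm.$$
Thus $\bb(x)=0$. A local defining function vanishes on $\Gamma_1$ and has $Y\Phi>0$, so \eqref{eq:chain} gives also $\bb(y)=0$. Hence $\bb$ vanishes on smooth functions. A Lipschitz function on $\Gamma_1$ extends to $\He^1$, and by group convolution it is a locally uniform limit of smooth equi-Lipschitz functions. Therefore $\bb=0$.

The first part of (ii) is Proposition \ref{prop:theta}(ii). Let $\gamma=(x,y,z)$ be a Lipschitz curve. The restrictions of $\Theta_j\circ\gamma$ to $\gamma^{-1}(\Gamma_1)$ have equi-Lipschitz extensions to $[0,1]$ that tend uniformly to $0$. The derivatives of these extensions tend weakly$^*$ to $0$. On the other hand, almost everywhere on $\gamma^{-1}(\Gamma_1')$ they equal $X\Theta_j(\gamma)\,x'$, which tends to $x'/2$. So $x'=0$ almost everywhere on this set, and then $y'=0$ by \eqref{eq:tang}.
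\end{proof}

\begin{remark}
There is no shortage of curves in $\Gamma_1$. A solution of $\zeta'=\phi_k(t,\zeta)$ satisfies $|\zeta''|\le2$, and passing to the limit we find, through every point, a curve of the form $(t,\zeta'(t),\zeta(t))$ that is Lipschitz and contained in $\Gamma_1$. Each of these curves spends almost all of its time in the null set $\Gamma_1\setminus\Gamma_1'$.
\end{remark}

\section{A cylinder in $\He^n$ via integration by parts}\label{sec:n}

For $n\ge2$ we take
$$E_n=\{x_2>H(x_1)\},\qquad\Gamma_n=\partial E_n=\{x_2=H(x_1)\},$$
for a suitable Lipschitz function $H\in C^1(\R)$ with $H(0)=0$. Clearly $E_n$ is a regular domain.

\subsection{Construction of the profile}

Let $r_k=2^{-k!}$, so that $r_k=r_{k-1}^k$.

\begin{lemma}\label{lem:H}
There are a constant $C$, a Lipschitz function $H\in C^1(\R)$ with $H(0)=0$, and continuous $2\pi$-periodic functions $a_k$, $k\ge4$, such that:
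\begin{itemize}
\item[(i)] $0\le a_k\le N_k^{-2/3}$, and the measure of $\{t\in[0,2\pi]:a_k(t)<\frac12N_k^{-2/3}\}$ tends to $0$;
\item[(ii)] for every $k\ge4$ and $t_0\in\R$ there are $c_0,c_1\in\R$ with $|c_1|\le C$ and
$$\big|H(t)-c_0-c_1t-r_ka_k(t_0)\sin(t/r_k)\big|\le C\Big(\frac{|t-t_0|^2}{r_{k-1}}+r_k^2\Big)\qquad\text{for }|t-t_0|\le1.$$
\end{itemize}
\end{lemma}

\begin{proof}
Fix $j\ge2$ and put $N=2^j$, $\theta=N^{-2/3}$ and $\ep=N^{-1/12}$, so that $2\theta\le\ep$. For $k\in I_j$ we define recursively
$$h_k=\sum_{i\in I_j,\ i<k}a_i\cos(t/r_i),\qquad a_k=\theta\,(1-h_k^2/\ep^2).$$
If $|h|\le\ep$ then $|h|+\theta(1-h^2/\ep^2)\le\ep$. By induction, all the partial sums over the block are bounded by $\ep$, and $0\le a_k\le\theta$.

Also by induction, $h_k$ and $a_k$ are trigonometric polynomials of degree at most $2/r_{k-1}$ and $4/r_{k-1}$ respectively. Hence $a_k\cos(t/r_k)$ is orthogonal to $h_k$, and the mean of $h_k^2$ is at most $N\theta^2$. It follows that the set $\{a_k<\theta/2\}=\{h_k^2>\ep^2/2\}$ has density at most $2N\theta^2/\ep^2=2N^{-1/6}$. This proves (i).

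Since $\sum_j2^{-j/12}<\infty$, the series $\sum_{k\ge4}a_k\cos(t/r_k)$ converges uniformly. Let $H$ be the primitive of its sum that vanishes at $0$. To prove (ii) we integrate the series from $t_0$ to $t$.

The sum of the terms with $i<k$ is bounded by $C$ and has degree at most $2/r_{k-1}$. By Bernstein's inequality it is $C/r_{k-1}$-Lipschitz, and the same is true of $a_k$. Replacing these two functions by their values $c_1$ and $a_k(t_0)$ at $t_0$ changes the integral by at most $C|t-t_0|^2/r_{k-1}$. For $i>k$, an integration by parts bounds the integral of $a_i\cos(t/r_i)$ by $Cr_i/r_{i-1}$, and these numbers add up to at most $Cr_k^2$.
\end{proof}

\subsection{Maps into the cylinder}

The next lemma, of Whitney type, measures what a map gains from the holes in its domain.

\begin{lemma}\label{lem:whitney}
Let $\K$ be a Carnot group, $A\subset\K$ compact and $f=(x,y,z):A\to\He^n$ Lipschitz. Let $\hat x,\hat y:\K\to\R^n$ be Lipschitz, with $|\hat x-x|+|\hat y-y|\le\sigma$ on $A$. Then there is a locally Lipschitz function $\hat z:\K\to\R$ such that
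$$\Big|\nabla\hat z-\sum_{i=1}^n\hat y_i\nabla\hat x_i\Big|\le C\big(\dist(\cdot,A)+\sigma\big)\qquad\text{a.e. in }\K,$$
where $C$ depends only on $n$ and on the Lipschitz constants of $f,\hat x,\hat y$.
\end{lemma}

\begin{proof}
For $a\in A$ let $z_a=z(a)+y(a)\cdot(\hat x-x(a))$. Then
$$z_a-z_{a'}=\big[z(a)-z(a')-y(a')\cdot(x(a)-x(a'))\big]+(y(a)-y(a'))\cdot(\hat x-x(a)).$$
By \eqref{eq:dist} we get $|z_a(p)-z_{a'}(p)|\le C_0(\sfd(p,a)^2+\sfd(p,a')^2+\sigma^2)$. Define
$$\hat z(p)=\min_{a\in A}\big\{z_a(p)+2C_0\sfd(p,a)^2\big\},$$
which is locally Lipschitz. If $a$ attains the minimum at $p$, comparison with a point $a'\in A$ nearest to $p$ gives $\sfd(p,a)^2\le3\dist(p,A)^2+\sigma^2$. Moreover $z_a+2C_0\sfd(\cdot,a)^2$ touches $\hat z$ from above at $p$. So, if $\hat z$ and $\hat x$ are horizontally differentiable at $p$, then $|\nabla\hat z(p)-\sum_iy_i(a)\nabla\hat x_i(p)|\le4C_0\sfd(p,a)$. We conclude because $|y(a)-\hat y(p)|\le\sigma+C\sfd(p,a)$.
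\end{proof}

By \eqref{eq:tang} a Lipschitz map into $\Gamma_n$ has rank at most $2n-1$. We show that it always misses one more direction.

\begin{theorem}\label{thm:rank}
Let $n\ge2$, let $A$ be a compact subset of any Carnot group $\K$, and let $f:A\to\Gamma_n$ be Lipschitz. Then $Df$ has rank at most $2n-2$ almost everywhere in $A$.
\end{theorem}

\begin{proof}
Write $f=(x,y,z)$. Extend the $y_i$, and the $x_i$ with $i\ne2$, to compactly supported Lipschitz functions on $\K$. Put $x_2=H\circ x_1$ and $F=(x,y)$. Suppose that the conclusion fails. Since $\nabla x_2$ is parallel to $\nabla x_1$, after shrinking $A$ we may assume that $A$ has positive measure and that, on $A$,
\begin{equation}\label{eq:gram}
\text{the Gram determinant of the }2n-1\text{ vectors }\nabla x_i\ (i\ne2),\ \nabla y_i\text{ is at least }2\kappa>0.
\end{equation}
From now on constants may depend on $\K$, $A$, $f$, $F$ and $\kappa$, but not on $j$ and $k$, which are large.

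\textbf{Step 1: choice of a scale.} Let $\varphi_0\in C_c^\infty(\K)$ be a symmetric probability density, let $\varphi=\varphi_0*\varphi_0$, and let $s$ be the step of $\K$. We set $\varrho_k=r_k^{2s}$ and
$$P_ku(p)=\int_\K\varphi(g)\,u\big((\delta_{\varrho_k}g)^{-1}p\big)\,\d g,\qquad F_k=P_kF.$$
The operator $P_k$ commutes with $\nabla$, so the $F_k$ are equi-Lipschitz. On bounded sets, in exponential coordinates, $C^{-1}|p-p'|\le\sfd(p,p')\le C|p-p'|^{1/s}$. Also, the derivatives of the kernel of $P_{k-1}$ are bounded by a fixed power of $1/r_{k-1}=r_k^{-1/k}$. Hence, on a fixed ball containing a neighbourhood of $A$,
\begin{equation}\label{eq:moll}
|F_k-F|\le Cr_k^2,\qquad{\rm Lip}(\nabla F_{k-1})\le r_k^{-1/2}.
\end{equation}

On $L^2(\K)$ the operators $P_k$ are self-adjoint, with $0\le P_k\le{\rm Id}$ and $\|P_kP_{k-1}-P_{k-1}\|\le C\varrho_k/\varrho_{k-1}$. Since $\langle P_{k-1}u,u\rangle\ge\|P_{k-1}u\|^2$, we obtain
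$$\|P_ku-P_{k-1}u\|^2\le\|P_ku\|^2-\|P_{k-1}u\|^2+C\frac{\varrho_k}{\varrho_{k-1}}\|u\|^2,$$
and the right hand side has a finite sum over $k$. Moreover the sets $\Omega_k=\{r_k^2<\dist(\cdot,A)\le kr_k\}$, $k\geq4$, are disjoint and have bounded union. Therefore
$$\sum_{k\ge4}\int_\K e_k<\infty,\qquad\text{where }e_k=|\nabla F_k-\nabla F_{k-1}|^2+\chi_{\Omega_k}.$$
Given $j$, put $N=2^j$ and $\Lambda=N^{1/4}$. We choose $k\in I_j$ with $\int e_k\le C/N$, and write $r=r_k$.

\textbf{Step 2: choice of a ball.} We claim that there is $p\in A$ such that:
\begin{itemize}
\item[(1)] the mean of $e_k$ on $B_{\Lambda r}(p)$ is at most $C/N$;
\item[(2)] the determinant in \eqref{eq:gram}, computed with $\nabla F_{k-1}(p)$, is at least $\kappa$;
\item[(3)] $a:=a_k(x_1(p))\ge\frac12N^{-2/3}$.
\end{itemize}
By Fubini's theorem and Chebyshev's inequality, (1) holds on at least half of $A$ if $C$ is large. Condition (2) fails on a subset of $A$ whose measure tends to $0$, because $\nabla F_{k-1}\to\nabla F$ in $L^2$. The same is true of (3), by Lemma \ref{lem:H}(i): since $\nabla x_1\ne0$ on $A$, the image under $x_1$ of the Haar measure restricted to $A$ is absolutely continuous. This proves the claim.

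We now rescale to the ball $B=B_\Lambda$, and denote by $\|\cdot\|_1$ and $\|\cdot\|_2$ the norms for the normalized Haar measure of $B$. Let
$$(\tilde x,\tilde y)(g)=r^{-1}F_k(p\,\delta_rg).$$
We apply Lemma \ref{lem:whitney} to $F_k$, with $\sigma=Cr^2$, and put $\tilde z(g)=r^{-2}\hat z(p\,\delta_rg)$. On $B_{\Lambda r}(p)$ the distance from $A$ is at most $\Lambda r\le kr$, and outside $\Omega_k$ it is at most $r^2$. So, by (1), the defect $\omega=\nabla\tilde z-\sum_i\tilde y_i\nabla\tilde x_i$ satisfies
\begin{equation}\label{eq:defect}
|\omega|\le C\Lambda\ \text{ on }B,\qquad\|\omega\|_1\le C\Lambda/N.
\end{equation}

We call affine a function of the form ${\rm const}+\langle v,\pi\rangle$. Write
$$\tilde x=\xi+U,\qquad\tilde y=\zeta+V,$$
where $(\xi,\zeta)$ is affine with gradient $\nabla F_{k-1}(p)$, and $U,V$ have zero mean on $B$. By (1), \eqref{eq:moll} and the Poincar\'e inequality on balls \cite{Jer},
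\begin{equation}\label{eq:UV}
\|\nabla U\|_2+\|\nabla V\|_2\le CN^{-1/2},\qquad\|U\|_2+\|V\|_2\le C\Lambda N^{-1/2}.
\end{equation}
Being $C$-Lipschitz, $U$ and $V$ are also bounded by $C\Lambda$. Subtracting $\zeta(0)$ from $\tilde y$ and $\zeta(0)\cdot\tilde x$ from $\tilde z$ does not change $\omega$, so we may assume that $|\zeta|\le C\Lambda$ on $B$.

Let $G=\tilde z-\zeta\cdot U$, minus its value at the centre of $B$. Then
\begin{equation}\label{eq:G}
\nabla G=\sum_{i=1}^n\big[(\zeta_i+V_i)\nabla\xi_i-U_i\nabla\zeta_i\big]+\omega',\qquad\omega'=\omega+\sum_{i=1}^nV_i\nabla U_i.
\end{equation}
By \eqref{eq:defect} and \eqref{eq:UV} we have $\|\omega'\|_1\le C\Lambda/N=CN^{-3/4}$. Also $|\nabla G|\le C\Lambda$, and so $|G|\le C\Lambda^2$ on $B$.

Finally we use the equation of $\Gamma_n$. By Lemma \ref{lem:H}(ii) with $t_0=x_1(p)$, and by \eqref{eq:moll}, we have $\tilde x_2-c_1\tilde x_1-c_0/r=a\sin\tilde x_1+O(1/N)$ on $B$. That is,
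\begin{equation}\label{eq:constraint}
U_2-c_1U_1=a\sin\tilde x_1-w+O(1/N),\qquad w=\xi_2-c_1\xi_1-c_0/r.
\end{equation}
By \eqref{eq:UV} this gives $\|w\|_2\le C\Lambda N^{-1/2}$. Since $w$ is affine, we deduce that
\begin{equation}\label{eq:w}
|w|\le C\Lambda N^{-1/2}\ \text{ on }B,\qquad|\nabla w|\le CN^{-1/2}.
\end{equation}

\textbf{Step 3: integration by parts.} By (2) there are left invariant horizontal vector fields $S,T$ of norm at most $C$ such that
$$S\xi_1=1,\qquad T\xi_i=0\ \ (i\ne2),\qquad T\zeta_1=-c_1,\quad T\zeta_2=1,\quad T\zeta_i=0\ \ (i\ge3).$$
For $\chi\in C_c^\infty(B_1)$ we denote by $[u,\chi]$ the mean over $B$ of $u\,e^{{\rm i}\xi_1}\,\chi\circ\delta_{1/\Lambda}$. Since $S$ and $T$ have zero divergence, for every Lipschitz $u$ we have
\begin{equation}\label{eq:ibp}
[u,\chi]={\rm i}\,[Su,\chi]+\frac{\rm i}{\Lambda}[u,S\chi],\qquad[Tu,\chi]=-\frac1\Lambda[u,T\chi].
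\end{equation}
In the following estimates the constants depend also on finitely many derivatives of $\chi$.

If $u$ is a component of $U$ or $V$, the first identity and \eqref{eq:UV} give $|[u,\chi]|\le CN^{-1/2}$. If $u$ is affine and $|u|\le C\Lambda$ on $B$, then $S^2u=0$, and iterating the first identity we get $|[u,\chi]|\le C\Lambda^{-4}=C/N$. By \eqref{eq:G} it follows that $|[SG,\chi]|\le CN^{-1/2}$. Applying the first identity four times to $G$, we obtain
$$|[G,\chi]|\le CN^{-1/2}+C\Lambda^{-4}\Lambda^2\le CN^{-1/2}.$$
Using this with $T\chi$ in place of $\chi$, the second identity in \eqref{eq:ibp} yields
\begin{equation}\label{eq:upper}
|[TG,\chi]|\le CN^{-3/4}.
\end{equation}

On the other hand, by \eqref{eq:G} and the choice of $T$,
$$TG=(\zeta_2+V_2)\,T\xi_2-(U_2-c_1U_1)+\langle\omega',T\rangle.$$
Here $T\xi_2=Tw$ is a constant, of size at most $CN^{-1/2}$ by \eqref{eq:w}. So \eqref{eq:constraint} and the previous estimates give
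\begin{equation}\label{eq:lower}
[TG,\chi]=-a\,[\sin\tilde x_1,\chi]+O(N^{-3/4}).
\end{equation}
Fix $\chi$ with mean $1$ on $B_1$. We have $\|\sin\tilde x_1-\sin\xi_1\|_1\le\|U_1\|_2\le CN^{-1/4}$. Moreover $e^{{\rm i}\xi_1}\sin\xi_1=\frac{\rm i}2(1-e^{2{\rm i}\xi_1})$, and an integration by parts along $S$ shows that the term $e^{2{\rm i}\xi_1}$ contributes $O(1/\Lambda)$. Hence $[\sin\tilde x_1,\chi]={\rm i}/2+O(N^{-1/4})$.

Comparing \eqref{eq:upper} with \eqref{eq:lower} we find $a\le CN^{-3/4}$. For large $j$ this contradicts $a\ge\frac12N^{-2/3}$.
\end{proof}

\section{Parametrizations in Carnot groups}\label{sec:all}

Let $\G$ be a non-abelian Carnot group. A nonzero linear form $\lambda$ on $\g_2$ defines a skew form $\lambda([\cdot,\cdot])$ on $\g_1$, of some rank $2n\ge2$. The kernel of this skew form, together with $\ker\lambda$ and the layers $\g_i$ with $i\ge3$, spans an ideal whose quotient is a Heisenberg algebra. So there is a surjective homomorphism
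$$\sfq:\G\to\He^n$$
that commutes with the dilations. We call any such map a Heisenberg quotient of $\G$.

\subsection{Vertical hyperplanes}

\begin{theorem}\label{thm:planes}
Let $\sfq:\G\to\He^n$, $n\ge1$, be a Heisenberg quotient. Then $E=\sfq^{-1}(E_n)$ is a regular domain, and
$$\Ha^{Q-1}\big(f(A)\cap\partial E\big)=0$$
for every vertical hyperplane $\W\subset\G$, every $A\subseteq\W$ and every Lipschitz map $f:A\to\G$.
\end{theorem}

\begin{proof}
If $\Phi$ is a local defining function of $E_n$, then $\Phi\circ\sfq$ is one of $E$. So $E$ is regular and $\partial E=\sfq^{-1}(\Gamma_n)$.

Put $\Gamma_n'=\Gamma_n$ for $n\ge2$. In all cases $\Ha^{2n+1}(\Gamma_n\setminus\Gamma_n')=0$. Inside a fixed bounded set, the preimage under $\sfq$ of a ball of radius $r\le1$ has Haar measure at most $Cr^{2n+2}$, and so does its $r$-neighbourhood. Thus it can be covered by $Cr^{2n+2-Q}$ balls of radius $r$. It follows that
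$$\Ha^{Q-1}\big(\sfq^{-1}(\Gamma_n\setminus\Gamma_n')\big)=0.$$

Since $\partial E$ is closed, we may assume that $A$ is compact and $f(A)\subseteq\partial E$. Suppose that $\Ha^{Q-1}(f(A))>0$. By Lemma \ref{lem:sard} there is a compact set $A'\subseteq A$ of positive measure on which $Df$ is injective and $\sfq\circ f$ takes values in $\Gamma_n'$. The first layer of $\W$ has codimension one in $\g_1$. So, by \eqref{eq:tang}, the image of $Df$ is the whole orthogonal complement of $\nabla(\Phi\circ\sfq)$. Therefore $D(\sfq\circ f)$ has rank $2n-1$ almost everywhere in $A'$.

If $n=1$, this contradicts Theorem \ref{thm:noder}(ii), applied along the horizontal lines of $\W$. If $n\ge2$, let $\K\subseteq\W$ be the Carnot subgroup generated by the first layer of $\W$; its own distance is not smaller than $\sfd$. By Fubini's theorem there is a left coset of $\K$ in which $D(\sfq\circ f)$ has rank $2n-1$ on a set of positive measure. This contradicts Theorem \ref{thm:rank}.
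\end{proof}

\begin{remark}
For $n\ge2$ the space $(\Gamma_n,\sfd)$ is Ahlfors regular, and all its tangents, at every point, are isometric to a vertical hyperplane of $\He^n$. The latter is bi-Lipschitz equivalent to the Carnot group $\He^{n-1}\times\R$. So Bate's theorem \cite{Bate}, by which Euclidean tangents and positive lower density imply rectifiability, does not extend to these Carnot tangents.
\end{remark}

\subsection{Arbitrary models}

We now strengthen the conclusion for bi-Lipschitz maps. By compactness, the obstruction of Theorem \ref{thm:planes} persists for sets that are close enough to a hyperplane. We can then insert copies of $\Gamma_n$ at scales where a given model is much flatter.

\begin{theorem}\label{thm:models}
Let $\G$ be a non-abelian Carnot group, and let $\sfY$ be a complete and separable metric space on which $\Ha^{Q-1}$ is $\sigma$-finite. Then there is a regular domain $E\subset\G$, with nonempty boundary, such that every subset of $\partial E$ admitting a bi-Lipschitz embedding into $\sfY$ is $\Ha^{Q-1}$-negligible.
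\end{theorem}

\begin{proof}
Fix a Heisenberg quotient $\sfq:\G\to\He^n$. Choose the scalar product on $\g_1$ so that $\sfq$ acts on it as an orthogonal projection. Then $\sfq$ maps closed balls onto closed balls of the same radius.

\textbf{Step 1: reduction to flat models.} Call a compact subset of $\sfY$ admissible if it embeds bi-Lipschitzly into the boundary of a regular domain of $\G$. By $\sigma$-finiteness there are countably many admissible sets whose union contains every admissible set up to a null set. Let $K_1,K_2,\dots\subset\G$ be their embedded images. Bi-Lipschitz embeddings into $\sfY$ extend to closures. So it suffices to find $E$ such that no compact subset of $\partial E$ with positive measure embeds bi-Lipschitzly into some $K_i$.

By \eqref{eq:taylor} there are functions $\omega_i$, with $\omega_i(r)\to0$ as $r\to0$, such that for every $p\in K_i$ some unit vector $\nu\in\g_1$ satisfies
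\begin{equation}\label{eq:flat}
|\langle\nu,\pi(p^{-1}p')\rangle|\le r\,\omega_i(r)\qquad\forall\,r>0,\ p'\in K_i\cap\bar B_r(p).
\end{equation}

\textbf{Step 2: a stable obstruction.} After a translation and a rotation, $\Gamma_n$ is given near $0$ by $\{\Phi_*=0\}$, with $\Phi_*(0)=0$ and $\nabla\Phi_*(0)=\nabla x_1$. Fix $\eta\in C_c^\infty(B_2)$ equal to $1$ on $\bar B_1$. For $j\ge1$ let
$$\Psi_j=\eta\,(t^{-1}\Phi_*\circ\delta_t-x_1)\in C^1_H(\He^n),$$
with $t$ so small that $|\nabla\Psi_j|\le2^{-j-2}$. Then $\Psi_j(0)=0$, and $\{x_1+\Psi_j=0\}\cap\bar B_1$ lies in a translated, rotated and dilated copy of $\Gamma_n$.

We claim that there is $\tau_j\in(0,1)$ for which the following situation is impossible:
\begin{itemize}
\item[$(*)$] $Z\subseteq\bar B_1\subset\G$ is compact, with Hausdorff content $\Ha^{Q-1}_\infty(Z)\ge1/j$; for some rotation $O$ we have $|(x_1+\Psi_j)\circ O\circ\sfq|\le\tau_j$ on $Z$; and for some unit vector $\nu$ there is a $j$-bi-Lipschitz embedding of $Z$ into $\bar B_{2j}\cap\{|\langle\nu,\pi\rangle|\le\tau_j\}$.
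\end{itemize}
Otherwise, for this $j$, take examples with tolerances tending to $0$. Along a subsequence the rotations and the vectors $\nu$ converge, and the graphs of the embeddings converge in the Hausdorff distance. Hausdorff content is upper semicontinuous along converging compact sets. In the limit we get a set of positive $\Ha^{Q-1}$ measure that is a bi-Lipschitz image of a subset of a vertical hyperplane. It lies in a left translate of $\tilde\sfq^{-1}(\Gamma_n)$, for some Heisenberg quotient $\tilde\sfq$. This contradicts Theorem \ref{thm:planes}.

\textbf{Step 3: construction of $E$.} We define $\Phi_j\in C^1_H(\He^n)$ with $\Phi_j-x_1$ compactly supported and $|\nabla\Phi_j-\nabla x_1|\le\frac12-2^{-j-1}$, starting from $\Phi_0=x_1$ and $s_0=\tau_0=1$. Given $\Phi_{j-1}$, choose $s_j\in(0,\tau_{j-1}s_{j-1}/8]$ so small that
\begin{gather}
2j\,\omega_i(2js_j)\le\tau_j\qquad\text{for }i\le j,\label{eq:s1}\\
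\big|\Phi_{j-1}(p\,\delta_{s_j}g)-\Phi_{j-1}(p)-s_j\langle\nabla\Phi_{j-1}(p),\pi(g)\rangle\big|\le\tau_js_j/8\qquad\text{for }p\in\He^n,\ g\in\bar B_1.\label{eq:s2}
\end{gather}
Let $\mathcal P_j$ be a maximal $4s_j$-separated subset of $\{\Phi_{j-1}=0\}\cap\bar B_j$. For $p\in\mathcal P_j$ write $\langle\nabla\Phi_{j-1}(p),\pi\rangle=c_p\,x_1\circ O_p$, with $c_p\in[1/2,2]$ and $O_p$ a rotation. We set
$$\Phi_j(g)=\Phi_{j-1}(g)+\sum_{p\in\mathcal P_j}c_ps_j\,\Psi_j\big(O_p\delta_{1/s_j}(p^{-1}g)\big).$$
The new terms have disjoint supports. Hence $|\nabla\Phi_j-\nabla\Phi_{j-1}|\le2^{-j-1}$ and $|\Phi_j-\Phi_{j-1}|\le s_j$. So the $\Phi_j$ converge to some $\Phi\in C^1_H(\He^n)$, with
\begin{equation}\label{eq:Phi}
|\nabla\Phi-\nabla x_1|\le1/2,\qquad|\Phi-\Phi_j|\le2s_{j+1}\le\tau_js_j/4.
\end{equation}
From \eqref{eq:s2} and \eqref{eq:Phi} we get, for $p\in\mathcal P_j$ and $g\in\bar B_1$,
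\begin{equation}\label{eq:near}
\Phi(p\,\delta_{s_j}g)=0\quad\Longrightarrow\quad|(x_1+\Psi_j)(O_pg)|\le\tau_j.
\end{equation}
Let $E=\{\Phi\circ\sfq>0\}$. It is a regular domain, and $\partial E$ is Ahlfors $(Q-1)$-regular by (F2).

\textbf{Step 4: conclusion.} Suppose that $A\subseteq\partial E$ is compact with positive measure, and that $f:A\to K_i$ is bi-Lipschitz. Let $a$ be a density point of $A$ in $\partial E$, and let $j$ be large.

The functions $\Phi$ and $\Phi_{j-1}$ have derivative at least $1/2$ along $X_1$. So the distance of a point from the zero set of either is at most twice the modulus of its value there. Since $|\Phi_{j-1}(\sfq(a))|\le2s_j$, there is $p\in\mathcal P_j$ within distance $8s_j$ of $\sfq(a)$. Since $\Phi_j(p)=0$, by \eqref{eq:Phi} the point $p$ is within $s_j/2$ of $\{\Phi=0\}$. Choose $\tilde p\in\sfq^{-1}(p)$ with $\sfd(\tilde p,a)\le8s_j$; then $\dist(\tilde p,\partial E)\le s_j/2$.

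By Ahlfors regularity and the choice of $a$, the set $A_j=A\cap\bar B_{s_j}(\tilde p)$ has measure at least $cs_j^{Q-1}$. By Ahlfors regularity again, $Z=\delta_{1/s_j}(\tilde p^{-1}A_j)$ has content at least $c'>0$, with $c'$ independent of $j$. By \eqref{eq:near}, $Z$ satisfies the second condition in $(*)$.

Finally pick $a'\in A_j$, and consider the map $g\mapsto\delta_{1/s_j}\big(f(a')^{-1}f(\tilde p\,\delta_{s_j}g)\big)$ on $Z$. For large $j$ it is $j$-bi-Lipschitz, so it takes values in $\bar B_{2j}$. By \eqref{eq:flat} and \eqref{eq:s1} its image lies in $\{|\langle\nu,\pi\rangle|\le\tau_j\}$ for some $\nu$. Thus $(*)$ occurs, a contradiction.
\end{proof}

Putting the two theorems together we can characterize the groups in which \eqref{eq:dg} has an analogue.

\begin{theorem}\label{thm:final}
Let $\G$ be a Carnot group of homogeneous dimension $Q$. The following are equivalent:
\begin{itemize}
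\item[(i)] $\G$ is abelian;
\item[(ii)] for every set $E$ of locally finite perimeter, $|D\chi_E|$ is concentrated on countably many Lipschitz images of subsets of vertical hyperplanes;
\item[(iii)] there is a complete and separable metric space $\sfY$, with $\sigma$-finite $\Ha^{Q-1}$ measure, such that for every set $E$ of locally finite perimeter $|D\chi_E|$ is concentrated on countably many bi-Lipschitz images of subsets of $\sfY$.
\end{itemize}
\end{theorem}

\begin{proof}
If $\G$ is abelian, De Giorgi's theorem gives (ii), and (iii) with $\sfY=\R^{Q-1}$. If $\G$ is not abelian, the domains of Theorems \ref{thm:planes} and \ref{thm:models} have locally finite and nonzero perimeter. By (F1), their perimeter measures vanish on each of the images allowed in (ii) and in (iii) respectively. So both statements fail.
\end{proof}

\end{document}
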